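# A tight approximation for max-min allocation with identical submodular valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized polynomial-time $(1-1/e-\varepsilon)$-approximation for max-min allocation when all players share one monotone submodular valuation. The number of players and the item values are unrestricted. The best previous ratio was $2/5$, and the new ratio matches the known hardness bound. For players with different submodular valuations, we obtain the same factor relative to the 1-out-of-$\lceil(1+\varepsilon)n\rceil$ maximin share, for all large $n$.

## 1. Introduction

We are given a set $M$ of $m$ items, a number $n$ of players, and a value oracle for a monotone submodular function $f$ with $f(\emptyset)=0$. The goal is to approximate
$$\mathrm{OPT}=\max_{M=B_1\sqcup\dots\sqcup B_n}\ \min_i f(B_i).$$
This number is also called the 1-out-of-$n$ maximin share of $f$.

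**Previous results.** The method of Krause et al. [12] gives a ratio of about $0.21$; see also Barman and Krishnamurthy [2]. Ghodsi et al. [10] obtained $1/3$, and Ben Uziahu and Feige [3] obtained $10/27$. These two bounds also hold for the maximin shares of players with different valuations. For identical valuations the best known ratio is $2/5$, due to Boehmer [4].

Any ratio above $1-1/e$ is NP-hard [11] and requires exponentially many value queries [14]. Both bounds hold for identical valuations; see [4], which poses the gap as an open problem. The ratio $1-1/e-\varepsilon$ was known when $n$ is constant [7] and when every item has very small value [6].

**New results.** We close the gap.

**Theorem 1.** For every fixed $\varepsilon>0$ there is a randomized polynomial-time algorithm that, with high probability, partitions $M$ into $n$ sets, each of value at least $(1-1/e-\varepsilon)\,\mathrm{OPT}$.

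**Theorem 2.** For every fixed $\varepsilon>0$ there is an $n_0$ with the following property. Given $n\ge n_0$ players with possibly different monotone submodular valuations, a randomized polynomial-time algorithm gives, with high probability, every player at least $1-1/e-\varepsilon$ times her 1-out-of-$\lceil(1+\varepsilon)n\rceil$ maximin share.

The exponent of the running time depends on $\varepsilon$ and is very large.

**Overview.** Sections 3–5 show how to serve almost all players. We mix optimal bundles that have similar prices. A theorem of Erdős then gives a product structure: a player needs any one item from each of a few long lists, together with a random set of items of small marginal value. Such demands can be rounded by bipartite matching.

Sections 6 and 7 serve the remaining players. Because $1-1/e<2/3$, an optimal bundle can spare any one of its items, with at most two exceptions.

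- Bundles with no exceptional item yield a surplus.
- Bundles with one exceptional item yield a reserve, which we use to repair failures.
- Bundles with two exceptional items give edges of a graph that we make nearly half-dense, and we handle them by matching.

The reserve and the dense-graph argument are in the spirit of the absorbing method [15].

## 2. Preliminaries

Put $\alpha=1-1/e$. From now on a *valuation* is a monotone submodular function $h:2^M\to[0,1]$, where $h(\emptyset)>0$ is allowed. Write $h(T\mid S)=h(S\cup T)-h(S)$, and $w(S)=\sum_{j\in S}w_j$ for a vector $w$. The random set $R(y)$ contains each item $j$ independently with probability $y_j$, and $X(r)=R(r\mathbf 1_X)$.

We use six standard facts.

**(F1)** If $h(j\mid\emptyset)\le\eta$ on the support of $y$, then $\operatorname{Var}h(R(y))\le\eta$. Indeed, the Efron–Stein inequality bounds the variance by $\mathbb E\sum_{j\in R}h(j\mid R-j)^2\le\eta$.

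**(F2)** Every set $S$ has weights $0\le w_j\le h(j\mid\emptyset)$, supported on $S$, with $w(S)\le1$ and $h(S\setminus U)\ge h(S)-w(U)$ for all $U$. Take the marginal values along any ordering of $S$.

**(F3)** For any sets $S_0,\dots,S_\ell$ we have $\sum_i h(S_i\mid\bigcup_{i'\ne i}S_{i'})\le1$. If the sets are random and exchangeable, each term therefore has expectation at most $1/(\ell+1)$.

**(F4) Continuous greedy [5].** For $z\ge0$ let $H(z)=\mathbb E\,h(R(y))$, where $y_j=1-e^{-z_j}\le z_j$. Then $\partial_jH=\mathbb E\,h(j\mid R(y))$, so $\mathbf 1_B\cdot\nabla H\ge h(B)-H$ for every set $B$. A trajectory with $z(0)=0$ and $z'\cdot\nabla H\ge v-H$ satisfies $H(z(\lambda))\ge(1-e^{-\lambda})v$. Also, $\mathbb E\,h(R(y))$ is concave in $y$ along nonnegative directions.

**(F5) Erdős [9].** Fix $k,b,\varepsilon$ and let $L$ be sufficiently large. In a product of at most $k$ sets of size $L$, every subset of density at least $\varepsilon$ contains a product of $b$-element subsets of the factors.

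**(F6) Multiplicative weights [1].** Consider polynomially many resources with positive capacities. Suppose that we can answer any positive prices with a nonnegative load vector that costs at most as much as the capacity vector, and that all load-to-capacity ratios are polynomially bounded. Then prices can be generated so that, after any sufficiently large polynomial number of rounds, the average load is at most $1+\delta$ times the capacity. Answers may depend on earlier rounds.

As usual, expectations are estimated by sampling and trajectories are followed in polynomially many small steps. This loses at most $\varepsilon$ in (F4), except with exponentially small probability, which we ignore. To *guess* means to try polynomially many possibilities. Final allocations can be checked with the oracle, so constant success probability suffices.

**Constants.** Assume $\varepsilon=1/q$ for an integer $q\ge1000$, and put
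$$\omega=\frac1{40q^2},\qquad c=\frac{\omega}{20q},\qquad \kappa=\frac{c}{10^5q}.$$
Let $\delta$ be sufficiently small in terms of $\varepsilon$, and put $\eta=\delta\varepsilon^2/8$. Lemma 3 defines an integer $k$ that depends only on $\varepsilon$ and $\delta$. Then choose $b$, $1/\gamma$, $s_0$, $N_0$ in this order, each sufficiently large in terms of the earlier constants. Put $\eta'=\varepsilon^3/(1000s_0)$. **The notation $O(\cdot)$ hides only absolute constants.**

## 3. Columns

In Sections 3–5 we are given an integer $N\ge N_0$ and at most two disjoint sets of items, called *sides*, with union $V_1$. We will limit how many items are used from each side.

A *column* for a valuation $h$ consists of:

- a *fixed part* $F$ with $|F|\le q$;
- at most $k$ *slots* $E_1,E_2,\dots$, each a set of $b$ items that lies in one side or avoids $V_1$;
- a *dust vector* $y\in[0,\gamma]^M$ with $y(V_1)\le\gamma N$.

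Slots may overlap or coincide. A *transversal* is $F$ together with one item from each slot. We require that every transversal $C$ satisfy
$$h(j\mid C)\le\eta\ \text{ for all } j\in\operatorname{supp}y,\qquad \mathbb E\,h(C\cup R(y))\ge\alpha-6\varepsilon.\tag{1}$$
The *load* of the column is the vector $\mathbf 1_F+\frac1b\sum_i\mathbf 1_{E_i}+y$. Its *price* under item prices $p$ is the inner product of $p$ with the load.

**Lemma 3.** There is a constant $L=L(\varepsilon,\delta,b,\gamma)$ with the following property. Let $h$, positive prices $p$, a number $P>0$ and $\lambda\in\{1,5\}$ be given. Suppose there exist $L$ disjoint sets $B$ with
$$h(B)\ge v,\qquad p(B)\le P,\qquad |B\cap V_1|\le\gamma N/5,$$
where $(1-e^{-\lambda})v\ge\alpha-\varepsilon$. Then we can find in polynomial time a column with empty fixed part and price at most $(1+\delta)\lambda P$.

*Proof.* Put
$$\ell=\lceil2/(\eta\varepsilon)\rceil,\quad k_0=\lceil2\ell/\eta\rceil,\quad\theta=\delta/(k_0+1),\quad k=k_0+\lceil5/\theta\rceil.$$
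Choose $L_0\ge5/\gamma$ large enough for (F5) with parameters $k,3b,\varepsilon$. Call an item *cheap* if its price is at most $\theta P$, and *expensive* otherwise. We first build slots of size $L_0$.

*Making cheap items have small marginals.* Start with no slots, and let $C_0$ denote a uniformly random transversal of the current slots. While there are $L_0$ cheap items $j$ with $\mathbb E\,h(j\mid C_0)\ge\eta/2$, make them a new slot. Each step raises $\mathbb E\,h(C_0)$ by at least $\eta/2$, so there are at most $2/\eta$ steps. At the end, the set $T$ of such cheap items has size less than $L_0$.

Repeat each slot $\ell$ times. This gives at most $k_0$ slots, whose random transversal $C_1$ is a union of $\ell$ independent copies of $C_0$. By (F3) and Markov's inequality, $\mathbb E_{C_0}h(C_0\mid C_1)\le\eta/2$ with probability at least $1-\varepsilon$. In that event, every cheap $j\notin T$ satisfies
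$$h(j\mid C_1)\le\mathbb E_{C_0}\big[h(C_0\mid C_1)+h(j\mid C_0)\big]\le\eta.\tag{2}$$

*Mixing the sets.* Ignore the fewer than $L_0$ sets $B$ that meet $T$. Each remaining set has fewer than $1/\theta$ expensive items. Its *type* is the sorted list of their prices, rounded down to multiples of $\theta^2P$. The number of types is bounded in terms of $\theta$. So for large $L$, some $L_0$ sets have the same type. Guess their expensive items, and let $P_0$ be the sum of the entries of the type. For each $i$, the $i$-th expensive items of these sets form a slot, which we repeat $\lambda$ times.

Consider the polytope of vectors that:

- equal $1/L_0$ on the guessed items;
- vanish on $T$ and on all other expensive items;
- lie in $[0,1/L_0]$ on the cheap items, where they have total price at most $P-P_0$ and total mass at most $\gamma N/5$ inside $V_1$.

This polytope contains the average indicator vector of our $L_0$ sets. Continuous greedy over it for time $\lambda$ therefore gives $z$ with $H(z)\ge\alpha-2\varepsilon$. Put $y_j=1-e^{-z_j}$ for cheap $j$, and $y_j=0$ otherwise. Then $y_j\le\gamma$ and $y(V_1)\le\gamma N$.

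In the random set defining $H(z)$, each expensive slot contributes a Poisson$(\lambda)$ number of independent uniform draws. By submodularity, the expected value is concave in the number of draws. By Jensen's inequality, using exactly $\lambda$ draws does not decrease it. Hence, for a uniformly random transversal $C$ of all slots, the quantity $\mathbb E[h(C\cup R(y))\mid C]$ has mean at least $\alpha-2\varepsilon$. It is at most $1$, so it is at least $\alpha-4\varepsilon$ with probability at least $2\varepsilon$.

*Passing to a product.* At least an $\varepsilon$ fraction of the transversals have both this property and (2). By (F5), the slots have subsets of size $3b$ all of whose transversals have both properties. There are only constantly many transversals. Exhaustive search, with expectations estimated to within $\varepsilon$, therefore finds subsets of size $3b$ that satisfy (1). In each subset keep $b$ items that lie in the same side or all avoid $V_1$.

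The price of the resulting column is at most
$$k_0\theta P+\lambda(P_0+\theta P)+\lambda(P-P_0)\le(1+\delta)\lambda P.\qquad\square$$

The algorithm tests (1), so any column it returns is valid even if the hypothesis of the lemma fails.

## 4. A fractional solution with slack

Let $h_1,h_2$ be valuations. A *plan* has three components.

1. Nonnegative weights $x_a$ on polynomially many columns $a$. Each column belongs to *population* $1$ or $2$ and is a column for $h_1$ or $h_2$, respectively. The total weight $\mu_i$ of population $i$ is its *mass*.
2. Fewer than $s_0$ *individuals* $(K,y)$, with $y\in[0,1]^M$. The *cores* $K$ are disjoint sets of size at most $1/\eta'$. Each individual satisfies $h_2(j\mid K)\le\eta'$ on $\operatorname{supp}y$. Its *value* $\mathbb E\,h_2(K\cup R(y))$ is at least $\alpha-6\varepsilon$.
3. A *reserve domain* $X\subseteq M\setminus V_1$.

The load of a plan is the weighted sum of the column loads plus the vectors $y$ of the individuals. Core items must have load zero. Given budgets $u_Y\le N$ for the sides $Y$, we also require:

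- **(P1)** Each item $j$ has load at most $1-2\delta-c\mathbf 1_X(j)$.
- **(P2)** Each item $j$ has $\varphi_j:=\sum_{a:\,j\in F_a}x_a+c\mathbf 1_X(j)\le\varepsilon/4$.
- **(P3)** Each side $Y$ has total load at most $u_Y+1$.

Now suppose that $\mathcal B_1,\mathcal B_2$ are families of nonempty sets, all pairwise disjoint, with $h_i(B)=1$ for $B\in\mathcal B_i$. Call an item $j\in B\in\mathcal B_i$ *soft* if $h_i(B-j)\ge0.65$. The families are hidden from the algorithm. It knows only their sizes $s_i\le N$ and, for each side $Y$, the number $u_Y\le N$ of items of $Y$ that they cover.

**Lemma 4.** Suppose every item covered by $\mathcal B_2$ is soft. Let $X\subseteq M\setminus V_1$ be given, and suppose every item of $X$ covered by $\mathcal B_1$ is soft. Then, with polynomially many guesses, we can compute a plan with reserve domain $X$ such that:

- $\mu_1\ge s_1-O(\delta N)$;
- if $s_2\ge s_0$, then $\mu_2\ge(1+4c)s_2$;
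- if $s_2<s_0$, there are $s_2$ individuals, each of value at least $\alpha-2\varepsilon$;
- the fixed parts put load at most $3\omega$ on each item.

*Proof.* Given positive prices $p$, let $p^\circ(B)$ be the price of the soft items of $B$.

**Claim.** Let $\mathcal B$ be one of the two families, with valuation $h$ and size $s\ge s_0$. We can compute column weights of mass $(1-O(\delta))s$ whose fixed parts put load at most $\omega$ on each item and whose price is at most
$$\sum_{B\in\mathcal B}\big(p(B)-10c\,p^\circ(B)\big).\tag{3}$$

We first show that such weights exist. The *top* of $B$ consists of its $q$ most expensive items, or all of $B$ if $|B|<q$. The rest is its *tail* $T_B$, of price $\tau_B$. We define two subsets of $B$.

First, deal the items of $B$ cyclically into $q$ piles in order of decreasing price. Every pile has price at least $\tau_B/q$. By (F3), some pile can be deleted at a loss of at most $1/q$ in value. This gives $B'\subseteq B$ with
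$$h(B')\ge1-\varepsilon,\qquad p(B')\le p(B)-\tau_B/q.$$

Second, let $F_B$ be the top of $B$ with its most expensive soft item deleted, if the top has a soft item. The deleted price is at least $(p^\circ(B)-\tau_B)/q$. Hence
$$h(F_B\cup T_B)\ge0.65,\qquad p(F_B)\le p(B)-p^\circ(B)/q.$$

Let $\bar P$ be the average of $p(B)$. Discard the at most $\delta s$ sets of price above $\bar P/\delta$. Discard the at most $40q/\gamma$ sets with $|B\cap V_1|>\gamma N/(20q)$. Sort the others into classes by rounding $p(B')$, $\tau_B$ and $p^\circ(B)$ up to positive multiples of $\delta\bar P$. Discard classes with fewer than $8qL$ members. There are $O(\delta^{-6})$ classes and $s_0$ is large, so at most $2\delta s$ sets are discarded in total.

Fix a remaining class. Apply Lemma 3 to its sets $B'$ with $\lambda=1$. This gives a *plain* column whose price, for every $B$ in the class, is at most
$$(1+\delta)\big(p(B)-\tau_B/q+\delta\bar P\big).$$

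Next choose at random $2L$ disjoint groups of $4q$ members of the class. Let $D_1,\dots,D_{2L}$ be the unions of the tails in these groups. For an independent uniformly random member $B$, (F3) gives $\mathbb E\,h(T_B\mid D_i)\le1/(4q)$. So the groups can be chosen such that $h(T_B\mid D_i)>\varepsilon$ for at most a quarter of the pairs $(B,i)$. Then at least half of the members $B$ are *lucky*, meaning that $h(T_B\mid D_i)\le\varepsilon$ for at least $L$ indices $i$.

For a lucky $B$, these indices satisfy $h(F_B\cup D_i)\ge0.65-\varepsilon$. Note that $(1-e^{-5})\,0.65>\alpha$. Apply Lemma 3 to $h(F_B\cup\cdot)$ with $\lambda=5$, and attach $F_B$ as the fixed part. This gives a *trimmed* column of price at most
$$p(B)-p^\circ(B)/q+20q(1+\delta)(\tau_B+\delta\bar P).$$

For each lucky $B$, put weight $\omega$ on its trimmed column and $1-\omega$ on the plain column. For each other remaining $B$, put weight $1$ on the plain column. The sets $F_B$ are disjoint, so the fixed load is at most $\omega$. Since $20q\omega\le(1-\omega)/q$, the terms in $\tau_B$ cancel in our favor. Thus $B$ contributes price at most
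$$p(B)-\mathbf 1[B\text{ lucky}]\,\frac{\omega}{q}\,p^\circ(B)+O(\delta)\big(p(B)+\bar P\big).$$
Half of each class is lucky, and $p^\circ$ varies by at most $\delta\bar P$ within a class. The total price is therefore at most (3) plus $O(\delta)s\bar P$. Since (3) is at least $s\bar P/2$, scaling all weights by $1-O(\delta)$ removes the error.

To compute such weights, run Lemma 3 on $h(F\cup\cdot)$ for every $F$ with $|F|\le q$, both values of $\lambda$, and all powers $P$ of $1+\delta$ in the relevant range. Then solve the linear program that minimizes the price over the columns found, subject to the mass and fixed-load constraints. The grid for $P$ only changes the $O(\delta)$ terms. This proves the claim.

Now apply (F6). The resources are the items, with capacity $1$, and the sides, with capacity $u_Y+1$. Given resource prices, let $p_j$ be the price of item $j$ plus the price of its side, if it has one. Suppose first that $s_2\ge s_0$. We answer with the sum of three loads:

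- the weights of the claim for $\mathcal B_1$, omitted if $s_1<s_0\le\delta N$;
- $1+5c$ times the weights of the claim for $\mathcal B_2$;
- the vector $c\mathbf 1_X$.

Charge the price of $c\mathbf 1_{X\cap B}$ to $B$. A set $B\in\mathcal B_1$ is charged at most $p(B)-10cp^\circ(B)+cp^\circ(B)\le p(B)$ in total. A set $B\in\mathcal B_2$ is charged at most $((1+5c)(1-10c)+c)\,p(B)\le p(B)$. Uncovered items of $X$ are charged less than their own price. So the answer costs at most as much as the capacities.

Suppose instead that $s_2<s_0$. Greedy selection shows that each $B\in\mathcal B_2$ has a subset $K$ of size at most $1/\eta'$ with $h_2(j\mid K)\le\eta'$ for all $j\in B$. Guess these cores and exclude their items from all columns. This does not affect $\mathcal B_1$.

For each core we run continuous greedy on $h_2(K\cup\cdot)$ for total time $1-c$, making one step in each round of (F6). The direction is the cheapest $\xi\in[0,1]^M$ that satisfies $\xi\cdot\nabla H\ge1-H$ and is supported on non-core items with $h_2(j\mid K)\le\eta'$. The vector $\mathbf 1_{B\setminus K}$ is feasible, so $p\cdot\xi\le p(B)$. The vectors $(1-c)\xi$ replace the second load above, and again each $B\in\mathcal B_2$ is charged at most $p(B)$. By (F4), the resulting individuals have value at least $\alpha-c-\varepsilon$.

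In both cases, average the answers and multiply all column weights and individual vectors by $1-6\delta$. This gives (P1)–(P3) and all the stated bounds. $\square$

## 5. Rounding

**Lemma 5.** Given a plan, we can sample a *reserve* distributed as $X(c)$ and compute pairwise disjoint sets such that, with probability at least $0.9$:

1. for $i=1,2$, population $i$ yields at least $(1-O(\delta))\mu_i-O(\sqrt{q\mu_i})$ sets of $h_i$-value at least $\alpha-10\varepsilon$;
2. each individual yields a further set of $h_2$-value at least $\alpha-10\varepsilon$;
3. the sets use at most $u_Y+\delta N$ items from each side $Y$.

The sets meet the reserve only in core items.

*Proof.* Let $\sigma_j$ and $d_j$ be the loads that the plan puts on $j$ through slots and through column dust, respectively.

**Step 1: select columns.** Sample the reserve. Independently create Poisson$(2x_a)$ copies of each column $a$. A copy is *isolated* if its fixed part avoids the reserve and the fixed parts of all other copies. By (P2), a given copy of $a$ is isolated with a computable probability $\pi_a\ge1-2q\cdot\varepsilon/4=1/2$. Give each copy a coin that succeeds with probability $1/(2\pi_a)$. *Select* the isolated copies whose coins succeed.

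The expected number of selected copies of $a$ is $x_a$. Let $U$ be the union of the reserve and the selected fixed parts. Then $\Pr[j\in U]=\varphi_j$.

We need a variance bound. Regard each reserve item as a selected object too. For any nonnegative numbers $v(o)$ assigned to columns and items,
$$\operatorname{Var}\sum_{o\text{ selected}}v(o)\le3q\,\mathbb E\sum_{o\text{ selected}}v(o)^2.\tag{4}$$
Indeed, the Efron–Stein inequality, in its Poisson form for the copies [13], bounds the variance by the rate-weighted sum of the expected squared changes caused by inserting one object. An insertion can select only the inserted object, and it deselects at most $q$ copies. So the squared change is at most $q+1$ times the sum of $v^2$ over the objects whose status changes. A selected copy is deselected at total rate at most $1/2$. This gives (4) with the factor $\frac32(q+1)\le3q$.

Applying (4), Cauchy–Schwarz and (P2) gives, for every vector $w\ge0$,
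$$\operatorname{Var}w(U)\le q\sum_jw_j^2.\tag{5}$$
Let $S_j$ and $D_j$ be the slot and dust loads on $j$ from the selected copies. Their means are $\sigma_j$ and $d_j$, and (4) gives
$$\operatorname{Var}S_j\le3qk/b,\qquad\operatorname{Var}D_j\le3q\gamma.\tag{6}$$

**Step 2: label items.** Independently give each item $j$ at most one label:

- "slot" with probability $(\sigma_j+\delta)/(1-\varphi_j)$, which is at most $\sigma_j+\delta+\varphi_j$;
- "dust" with probability $d_j+\delta$;
- the name of an individual $(K,y)$ with probability $y_j$.

By (P1), these probabilities sum to at most $1$.

**Step 3: fill slots.** Call $j$ *available* if it is labelled "slot", $j\notin U$, and $S_j\le\sigma_j+\delta/2$. Each slot of each selected copy puts weight $1/(b(\sigma_j+\delta/2))$ on each of its available items $j$. Every item receives total weight at most $1$. Discard each copy that has a slot of total weight less than $1$. By Hall's theorem, all slots of the remaining copies can be matched to distinct available items. Each remaining copy now has a transversal.

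**Step 4: distribute dust.** Consider each item $j\notin U$ that is labelled "dust" and has $D_j\le d_j+\delta$. Independently of other items, give it to at most one selected copy, choosing a copy with dust vector $y$ with probability $y_j/(d_j+\delta)$. Each individual receives its core and the items outside $U$ that bear its name.

**Analysis of one copy.** A selected copy *fails* if it is discarded or ends with value below $\alpha-10\varepsilon$. Insert one additional copy of $a$ into the outcome of Step 1. By the Mecke formula [13], the expected number of failing copies of $a$ is $2x_a$ times the probability that the inserted copy is selected and fails. We show that this probability is at most $\delta/2$.

Below, $U,S_j,D_j$ refer to the outcome before the insertion. The insertion adds at most $F_a$ to $U$, at most $k/b\le\delta/4$ to $S_j$, and at most $\gamma\le\delta/2$ to $D_j$.

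Consider a slot $E$ of $a$, and let
$$W=\sum_{j\in E}\frac{\mathbf 1[j\text{ is labelled slot and }j\notin U]}{b(\sigma_j+\delta/2)}.$$
Then $\mathbb EW\ge1+\delta/2$. By (5) and the independence of the labels, $\operatorname{Var}W=O(q/(b\delta^2))$. The weight of $E$ in Step 3 is at least
$$W-\frac2{b\delta}\Big(q+\big|\{j\in E:S_j>\sigma_j+\delta/4\}\big|\Big).$$
By (6), the subtracted term has expectation $O(qk/(b\delta^3))$. For large $b$, a union bound over the at most $k$ slots shows that the copy is discarded with probability at most $\delta/8$.

Now fix a transversal $C$ of $a$, and let $h$ and $y$ be the valuation and dust vector of $a$. Define
$$\psi(S)=\mathbb E\,h(C\cup R(y^S)),\qquad y^S_j=\mathbf 1_S(j)\,\frac{y_j}{d_j+\delta}.$$
This is a valuation with all marginals at most $\gamma/\delta$. Let $\Lambda$ be the set of items labelled "dust". Then $\mathbb E\,\psi(\Lambda)\ge\alpha-6\varepsilon$ by (1), and $\operatorname{Var}\psi(\Lambda)\le\gamma/\delta$ by (F1).

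Take the weights $w$ of (F2) for $\psi$ and $\Lambda$. They are independent of Step 1. Given $\Lambda$, the sum $w(U)$ has mean at most $\varepsilon/4$ and, by (5), variance at most $q\gamma/\delta$. By (6), the set $F_a\cup\{j:D_j>d_j+\delta/2\}$ has expected weight $O(q\gamma/\delta^2)$. Hence the set $\Lambda'$ of items considered in Step 4 satisfies $\psi(\Lambda')\ge\alpha-9\varepsilon$, except with probability $O(q\gamma/(\delta\varepsilon)^2)$.

Since $\gamma$ is chosen after $b$, this holds for all of the at most $b^k$ transversals simultaneously, except with probability $\delta/8$. In particular it holds for the transversal chosen in Step 3. Step 4 uses fresh randomness. By (1) and (F1), it loses more than a further $\varepsilon$ with probability at most $\eta/\varepsilon^2=\delta/8$. This proves the bound $\delta/2$.

**Conclusion.** The number of selected copies in population $i$ has mean $\mu_i$ and variance at most $3q\mu_i$. The expected number that fail is at most $\delta\mu_i$. By Chebyshev's and Markov's inequalities, statement 1 holds with probability at least $0.96$.

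For an individual, apply (F1), (F2) and (5) to $h_2(K\cup\cdot)$. Its set falls short of its value by more than $2\varepsilon$ with probability at most $7q\eta'/\varepsilon^2<1/(100s_0)$. So statement 2 holds with probability at least $0.99$.

Finally, fix a side $Y$. Its load from the selected copies and the individuals has mean at most $u_Y+1$. By (4), the variance is at most $3q(q+k+\gamma N)(N+1)$. Fixed parts and slots use no more items of $Y$ than their load on $Y$, because each slot lies in $Y$ or avoids it. Given Step 1, items are handed out in Step 4 independently, each with probability at most its load from dust vectors and individuals. Cores add at most $s_0/\eta'$ items. For small $\gamma$ and large $N$, Chebyshev's inequality gives statement 3 with probability at least $0.98$. $\square$

## 6. The structure of an optimal partition

We turn to Theorem 1 and assume $\mathrm{OPT}>0$. Some item $j$ satisfies $f(j)\le\mathrm{OPT}\le mf(j)$, so we can guess $T\in[(1-\varepsilon)\mathrm{OPT},\mathrm{OPT}]$. Replace $f$ by $\min(f/T,1)$. Call a set *good* if its value is at least $\alpha-11\varepsilon$. After rescaling $\varepsilon$, it suffices to find $n$ disjoint good sets.

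An item of value at least $0.65$ can be given to a player and removed, since this destroys only one optimal bundle. We may therefore assume that $f(j)<0.65$ for all $j$. Fix a partition of $M$ into $n$ sets of value $1$, which we call *bundles*.

An item is *large* if $f(j)\ge1/3$, and *small* otherwise. Let $X$ be the set of small items. Let $G$ be the graph on the large items in which $xy$ is an edge if $f(\{x,y\})\ge0.65$. Compute a maximum matching $\Pi_0$ of $G$, with $\nu$ edges and vertex set $V_0$. We are done if $\nu\ge n$, so assume $\nu<n$. Large items outside $V_0$ are *spare*.

There are three kinds of bundles $B$.

- A *pair bundle* contains an edge of $G$. Fix one such edge and call it the pair of $B$.
- A *loose bundle* contains no edge and has $f(B-j)\ge0.65$ for all $j\in B$.
- Every other bundle is *headed*.

**Lemma 6.** The small items of a headed bundle together have value at least $1/3$.

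*Proof.* Some $j\in B$ has $f(j\mid B-j)>0.35$, so $j$ is large. A second large item $j'\in B$ would give $f(\{j,j'\})>1/3+0.35$, which is an edge. Thus all items of $B-j$ are small, and $f(B-j)\ge1-f(j)>0.35$. $\square$

Guess the numbers $n_L$, $n_H$ of loose and headed bundles. Let $n_S$ be the number of spare items, and put
$$t=n_L+n_H+n_S.$$
The number of large items outside the pairs is
$$n_S+2\nu-2(n-n_L-n_H)\le2t.\tag{7}$$

**Bounded $t$.** Suppose $t\le t_0$, where $t_0$ is a large constant chosen after all the others. Guess the items counted in (7). The other large items have a perfect matching in $G$, which serves $n-n_L-n_H$ players. The guessed items and the small items contain all loose and headed bundles. The algorithm of Chekuri, Vondrák and Zenklusen [7] is an $(\alpha-\varepsilon)$-approximation for any constant number of players, so it serves the rest.

From now on $t>t_0$. Call a pair bundle *clean* if it has exactly two large items and both lie in $V_0$. By (7), at most $3t$ bundles are not clean.

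The number $n$ may be much larger than $t$, but we can afford to lose only a small fraction of $t$ in rounding. We therefore set most pairs aside.

### A dense graph of pairs

Let $\zeta$ be a small constant that depends only on $\varepsilon$, with $1/\zeta$ an integer. It is fixed in Section 7. The function $\Phi(r)=\mathbb E f(X(r))$ is concave, nondecreasing and at most $1$. Put $r_i=\zeta/(2^it)$. Since $\Phi(r_i)-\Phi(r_{i+1})\ge r_i\Phi'(r_i)/2$, some $0\le i<2/\zeta$ has $r_i\Phi'(r_i)\le\zeta$. Guess this $i$, put $Q=2^it$, and sample $Z\sim X(\zeta/Q)$. Then
$$t\le Q\le2^{2/\zeta}t,\qquad\mathbb E\sum_{j\in X}f(j\mid Z)\le\Phi'(r_i)\le Q.$$
The set $Z$ is only a reference set, and its items remain available.

Call a clean bundle $B$, and its pair, *regular* if $f(B\cap X\mid Z)\le0.01$. With probability at least $0.9$, all but $1003Q$ bundles are regular. Assume this event.

Let $G^+$ be the graph on $V_0$ in which $xy$ is an edge if $f(Z+x+y)\ge0.65$. It contains $G[V_0]$. For a regular pair $\{y,y'\}$ and any other $x\in V_0$, submodularity gives
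$$f(Z+x+y)+f(Z+x+y')\ge f(Z+y+y')+f(x)\ge0.99+\tfrac13>1.3.$$
Consequently,
$$\text{every vertex of }G^+\text{ has a neighbor in every regular pair.}\tag{8}$$
In particular, $G^+$ has $2\nu$ vertices and minimum degree at least $\nu-O(Q)$.

**Lemma 7.** There is an absolute constant $C^*\ge1$ with the following property. We can compute a matching $\Pi_1\subseteq\Pi_0$ and a partition of its vertex set $V_1$ into at most two sides such that every family of at most $t$ bundles extends to a family $\mathcal J$ of bundles satisfying (a)–(c). Here $u_Y$ is the number of items of side $Y$ covered by $\mathcal J$.

- **(a)** $|\mathcal J|\le C^*Q$ and $u_Y\le C^*Q$.
- **(b)** Deleting any $n-|\mathcal J|$ edges from $\Pi_1$ leaves exactly $u_Y$ matched items in each side $Y$.
- **(c)** Let $1\le\Delta\le Q$ be an integer, and let $U\subseteq V_1$ have at most $u_Y+\Delta$ items in each side $Y$. Then we can compute a matching of $G^+[V_1\setminus U]$ with at least $n-|\mathcal J|-\Delta$ edges, at most $C^*Q$ of which are outside $\Pi_1$.

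*Proof.* Let $C'$ be a sufficiently large absolute constant. The $O(Q)$ terms below do not depend on it. If $\nu\le C'Q$, take $\Pi_1=\emptyset$ and let $\mathcal J$ contain all $n\le\nu+t$ bundles. So assume $\nu>C'Q$.

Let $\mathcal J_0$ consist of the given family and all bundles that are not clean. It has at most $4t$ bundles and, by (7), at most $10t$ large items.

Write $\bar z$ for the partner of $z$ in $\Pi_0$. A *link* between distinct $x,y\in V_0$ is a path in $G^+$ of the form $x,z,\bar z,y$ or $x,z,\bar z,\bar w,w,y$. For each $x,y$, greedily compute a maximal family of links with disjoint interiors.

**Case 1: every family has at least $30Q$ links.** Take $\Pi_1=\Pi_0$, a single side, and $\mathcal J=\mathcal J_0$. Every bundle outside $\mathcal J$ has exactly two items in $V_0$, which gives (b).

For (c), note that $|U|\le11Q$. Delete the matching edges that meet $U$. Group the newly unmatched vertices outside $U$ into twos, leaving at most one over. For each group, augment along a link whose matching edges are still untouched. At most $2|U|<30Q$ matching edges are ever touched, so such a link exists. The resulting matching misses at most one vertex of $V_0\setminus U$, which proves (c).

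**Case 2: the family of some $x,y$ has fewer than $30Q$ links.** Let $I_x$ and $I_y$ be the sets of partners of the neighbors of $x$ and of $y$, respectively. Remove from both sets $x,\bar x,y,\bar y$ and all vertices of the links in the family. Both sets still have size at least $\nu-O(Q)$. By maximality, no edge of $G^+$ joins a vertex of $I_x$ to a vertex of $I_y$.

The two sets intersect. Otherwise they would cover all but $O(Q)$ vertices, so their union would contain a regular pair. That pair is an edge, so it would lie within one of the sets. A vertex of the other set would then contradict (8).

A vertex of $I=I_x\cap I_y$ has no neighbor in $I_x\cup I_y$. Hence $|I_x\cup I_y|\le\nu+O(Q)$, and so $|I|\ge\nu-O(Q)$. The set $I$ is independent, and therefore disjoint from its set of partners $\bar I$. By the minimum degree bound, each vertex of $I$ is adjacent to all but $O(Q)$ vertices of $\bar I$. So only $O(Q)$ vertices of $\bar I$ are adjacent to less than half of $I$.

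Delete these vertices and their partners. The remaining sets $I_1$ and $\bar I_1$ are the two sides, and $\Pi_1$ is the part of $\Pi_0$ between them. Any $x'\in I_1$ and $y'\in\bar I_1$ are joined by at least $\nu/2-O(Q)$ links $x',\bar z,z,y'$ with $z\in I_1$.

To form $\mathcal J$, first add to $\mathcal J_0$ the $O(Q)$ bundles that meet $V_0\setminus V_1$. Every other bundle has exactly two items in $V_1$. The sides have equal size, so $u_{I_1}-u_{\bar I_1}$ is even. If it is positive, some bundle outside $\mathcal J$ has two items in $\bar I_1$, and we add that bundle. The negative case is symmetric. After $O(Q)$ additions the two counts have a common value $u$, and $|\Pi_1|=u+n-|\mathcal J|$. This gives (a) and (b).

For (c), enlarge $U$ to exactly $u+\Delta$ items in each side, and delete the matching edges that meet it. The two sides now have equally many unmatched vertices outside $U$, and there are $O(Q)$ of them. Match them across the sides by augmenting along untouched links, which exist because $C'$ is large. The result is a perfect matching of $V_1\setminus U$. $\square$

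## 7. Proof of Theorem 1

Put $N=C^*Q$ and $\Delta=\lceil\delta N\rceil\le Q$. We distinguish three cases.

| Case | Condition | $g$ | $X'$ |
|---|---|---|---|
| S | $n_L+n_H\le\kappa n_S$ | $n_S$ | the spare items |
| H | not S, and $n_H\ge n_L$ | $n_H$ | the small items |
| L | not S, and $n_H<n_L$ | $n_L$ | not used |

In each case $g\ge\kappa t/4$. Thus $N/g$ is bounded in terms of $\varepsilon$ alone. Choose $\delta$ so small that the $O(\delta N)$ term in (10) below is at most $c\kappa g$. By the choice of $t_0$, both $g$ and $N$ are as large as we need.

### Choosing the populations

In Case L, let $h_2=f$ and let $\mathcal B_2$ consist of the $s_2=g$ loose bundles. All their items are soft.

In Cases H and S, the set $X'$ contains $g$ disjoint sets of value at least $1/3$. In Case H this is Lemma 6. Sample a second reference set $Z'\sim X'(5/g)$. Apply (F4) to $\min(f,1/3)$, moving along the average indicator vector of these $g$ sets. This gives
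$$\mathbb E\min\big(f(Z'),\tfrac13\big)\ge\tfrac13(1-e^{-5}).$$
By Markov's inequality, $f(Z')\ge0.3$ with probability at least $0.9$. Assume this event, and define
$$A=\{j\in M:f(Z'+j)\ge0.65\},\qquad s=\max(0,n-|A|),$$
$$h_2(S)=f\big((S\setminus A)\cup Z'\big).$$
At least $s$ bundles avoid $A$. Let $\mathcal B_2$ consist of $s_2=\min(s,\lfloor10\kappa g\rfloor)$ of them. An item $j\notin A$ has $f(j\mid Z')<0.35$, so all items of these bundles are soft for $h_2$.

In every case, extend $\mathcal B_2$ to a family $\mathcal J$ by Lemma 7. Put $\mathcal B_1=\mathcal J\setminus\mathcal B_2$ and $h_1=f$. Small items are soft for $f$, since $1-1/3>0.65$. Guess $s_1=|\mathcal J|-s_2$ and the budgets $u_Y$. Lemma 4 then gives a plan whose reserve domain is the set $X$ of small items.

### Enlarging the reserve in Case S

In Case S the reserve must also sample the spare items. Let $\Pi$ be $\Pi_0$ with $n-|\mathcal J|$ edges of $\Pi_1$ deleted. Since $\nu\ge n-n_L-n_H$,
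$$|\Pi|\ge|\mathcal J|-n_L-n_H\ge s_1-\kappa g.$$
Modify the plan in three ways.

- Multiply all weights and individual vectors by $1-c-2\delta$.
- For each edge of $\Pi$ that avoids the cores, add to population $1$ a column of weight $c$. Its fixed part is that edge, and it has no slots or dust.
- Enlarge the reserve domain to $M\setminus V_0$.

Conditions (P1) and (P2) hold because the new columns are disjoint from each other and from the new reserve domain. Condition (P3) follows from Lemma 7(b). By concavity, individuals keep value at least $\alpha-3\varepsilon$.

In all three cases we now have $\mu_1\ge s_1-c\kappa g-O(\delta N)$. We also have $\mu_2\ge(1+2c)s_2$ if $s_2\ge s_0$, and $s_2$ individuals otherwise. Round the plan by Lemma 5.

### Turning the reserve into boosters

Call $W$ a *booster* for a reference set $Z^*$ if $f(Z^*\mid W)\le\varepsilon$. This can be checked with the oracle, and it implies
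$$f(S\cup W)\ge f(S\cup Z^*)-\varepsilon\quad\text{for every }S.\tag{9}$$

Assign each reserve item independently and uniformly to one of two halves, one for $Z$ and one for $Z'$. Suppose $Z^*\sim X^*(r)$ is one of these reference sets. The set $X^*$ lies in the reserve domain, so the corresponding half contains a sample $X^*(c/2)$ that is independent of $Z^*$. From it, form $\lfloor c/(80qr)\rfloor$ disjoint random packets, each distributed as $X^*(40qr)$.

A packet stochastically contains the union of $40q$ independent copies of $Z^*$. By (F3) and Markov's inequality, it fails to be a booster with probability at most $1/40$. So with probability at least $0.95$, at least half of the packets are boosters. After we discard the at most $s_0/\eta'$ packets that contain core items, at least $c/(200qr)=500\kappa/r$ boosters remain.

Fix $\zeta\le500\kappa/C^*$. Then we have at least $C^*Q$ boosters for $Z$. In Cases H and S we also have at least $100\kappa g$ boosters for $Z'$. All boosters are disjoint from each other, from $V_0$, and from the rounded sets.

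The events concerning $Z$, $Z'$, the rounding and the boosters hold together with probability more than $1/2$. Assume that they do.

### Counting good sets

Apply Lemma 7(c) to the set $U$ of items of $V_1$ used in the rounding. Edges of $\Pi_1$ are good sets. By (9), each other edge becomes good when we add a booster for $Z$. The edges and population $1$ together give at least
$$(n-|\mathcal J|-\Delta)+s_1-c\kappa g-O(\delta N)=n-s_2-c\kappa g-O(\delta N)\tag{10}$$
disjoint good sets. This is at least $n-s_2-d$, where $d=\lceil2c\kappa g\rceil$.

Population $2$ or the individuals give at least $s_2$ further sets of $h_2$-value at least $\alpha-10\varepsilon$. If $s_2\ge s_0$, there are at least $(1+c)s_2$ of them.

In Case L these sets are good, and $cs_2=cg\ge d$. So we have $n$ good sets.

In Cases H and S, each such set becomes good when we delete its items in $A$ and add a booster for $Z'$. If $s_2=\lfloor10\kappa g\rfloor$, then $s_2\ge s_0$ and $cs_2\ge d$. There are enough boosters for $s_2+d$ sets, so we are again done.

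It remains to treat $s_2=s<10\kappa g$. Here we are short by at most $d$ sets. By (9), any item of $A$ together with any booster for $Z'$ is good.

If at least $20\kappa g$ boosters for $Z'$ meet $A$, take one item of $A$ from each of $d$ such boosters. Use $s+d$ other boosters to complete these $d$ items and the $s$ sets above. This gives $n$ good sets.

Otherwise at least $80\kappa g$ boosters for $Z'$ avoid $A$, and we use only these. Completing the $s$ sets gives a family of at least $n-d$ disjoint good sets, **at least $s$ of which avoid $A$**. While the family has fewer than $n$ sets, make one of two moves.

- If an item of $A$ lies in no set of the family, add a new set consisting of this item and a fresh booster.
- If a set contains two items of $A$, replace it by two sets, each consisting of one of these items and a fresh booster.

Each move adds one good set and leaves the sets that avoid $A$ unchanged. At most $d$ moves are made, so there are enough boosters. If neither move is possible, the items of $A$ lie in $|A|$ different sets. The family then has at least $|A|+s\ge n$ sets.

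In every case we obtain $n$ disjoint good sets. Distributing the remaining items arbitrarily proves Theorem 1. $\square$

## 8. Proof of Theorem 2

Let $n'=\lceil(1+\varepsilon)n\rceil$, and ignore players whose share is zero. Suppose first that we know a target $T_i>0$ for each player $i$ that is at most her 1-out-of-$n'$ share. Put $h_i=\min(f_i/T_i,1)$. Player $i$ then has $n'$ disjoint sets of $h_i$-value $1$. This has two consequences.

**(i)** Under any positive prices $p$, the $L$ cheapest of these sets each cost at most $p(M)/(n'-L)$. For large $n$, Lemma 3 with $\lambda=1$ and no sides finds a column for $h_i$ with empty fixed part and price at most $(1-2\varepsilon/3)\,p(M)/n$.

**(ii)** By (F4) and Markov's inequality, $h_i(M(5/n))\ge\alpha$ with probability at least $1-e^{-4}$.

By (i) and (F6), we obtain a probability distribution over columns for each player, with total load at most $1-\varepsilon/2$ on every item. Take $M$ as the reserve domain. Then (P1) and (P2) hold.

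Run the rounding of Section 5, except that in Step 1 each player independently selects exactly one column from her distribution. Inequalities (4)–(6) hold by independence. Replacing one player's column by a specified column raises the loads by at most the load of that column. So the analysis of one copy applies, and each player fails to obtain $\alpha-10\varepsilon$ with probability at most $\delta$. With probability at least $0.9$, at most $10\delta n$ players fail.

From the reserve, form $\lfloor cn/5\rfloor$ disjoint random packets, each distributed as $M(5/n)$. By (ii), a packet has $h_i$-value at least $\alpha$ with probability at least $1/2$. For a fixed player these events are negatively associated, so the Chernoff bound applies [8]. With probability $1-ne^{-\Omega(cn)}$, every player is satisfied by at least a quarter of the packets. Since $10\delta<c/25$, we can greedily give each failed player her own packet.

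Finally, the targets need not be known. As in Section 6, each player has a polynomial list of candidates, one of which lies between $1-\varepsilon$ times her share and her share. Go through her list in decreasing order. Lower her target and restart whenever the search in (i) fails for her, or a sampling estimate of the probability in (ii) is below $3/4$. With high probability neither happens once her target is at most her share, whatever the other targets are. The argument above uses only the columns found in (i) and the probability bound $1/2$, so it applies to the final targets. Rescaling $\varepsilon$ completes the proof. $\square$

Whether $n'$ can be replaced by $n$ when the valuations differ remains open.
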